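\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{asp}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\hs}{\mathbb{H}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hm}{\hat\mu}
\newcommand{\hl}{\hat\lambda}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title[Nonradial intercritical wave equations]{Sharp global wellposedness and scattering for nonradial defocusing intercritical wave equations on the hyperbolic space}
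\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the defocusing wave equation with a power nonlinearity on $\hs$, $d\ge4$, is globally well-posed and scatters for all data in the critical space $H^{s_c}\times H^{s_c-1}$, provided $\frac56<s_c<1$. No symmetry, smallness or a priori bound is assumed. For radial data we cover the whole intercritical range $\frac12<s_c<1$. Letting the curvature tend to zero, we also obtain global well-posedness on $\R^d$ for all data in $\dot H^{s_c}\times\dot H^{s_c-1}$ when $\frac56<s_c<1$. The proof rests on a weighted Strichartz estimate governed by the flux through light cones, and on an interaction Morawetz estimate with two independent times.
\end{abstract}
\maketitle

\section{Introduction}

We consider real solutions of the defocusing wave equation
\begin{equation}\label{nlw}
u_{tt}-\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\qquad u[0]=(u_0,u_1),
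\end{equation}
on $\hs$, $d\ge4$, where $u[t]=(u(t),u_t(t))$. The power is always intercritical, that is, $1+\frac4{d-1}<p<1+\frac4{d-2}$. Put
\[
s_c=\frac d2-\frac2{p-1}\in\Big(\frac12,1\Big),\qquad q_0=\frac{2(d+1)}{d-1},\qquad q=\frac{(d+1)(p-1)}2,
\]
and $\cH^\sigma=H^\sigma\times H^{\sigma-1}$.

\begin{defn}[Solutions]
A solution on an interval is a function $u$ which satisfies Duhamel's formula, has $u[t]$ continuous in $\cH^{s_c}$, and belongs to $L^{q_0}_{t,x}\cap L^q_{t,x}$ on compact subintervals.
\end{defn}

\begin{defn}[Global well-posedness and scattering]
The problem is globally well-posed for a class of data if each datum has a unique solution on $\R$, and this solution depends continuously on the datum in $C([-T,T];\cH^{s_c})$ for every $T$. A global solution scatters if there are free waves $u^\pm$ with $\|u[t]-u^\pm[t]\|_{\cH^{s_c}}\to0$ as $t\to\pm\infty$.
\end{defn}

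\subsection{Main results}

\begin{thm}[Global well-posedness and scattering on $\hs$]\label{main}
Let $d\ge4$. In each of the following cases \eqref{nlw} is globally well-posed in $\cH^{s_c}(\hs)$, and every solution belongs to $L^q(\R\times\hs)$ and scatters:
\begin{enumerate}
\item[(I)] $\frac56<s_c<1$, that is $1+\frac{12}{3d-5}<p<1+\frac4{d-2}$, and the data are arbitrary;
\item[(II)] $\frac12<s_c<1$ and the data are radial.
\end{enumerate}
If moreover $u[0]\in\cH^\sigma$ with $s_c<\sigma\le1$, then
\begin{equation}\label{poly}
\|u\|^q_{L^q(\R\times\hs)}\le C_\sigma\big(1+\|u[0]\|_{\cH^\sigma}\big)^{\frac{p+1}{2(\sigma-s_c)}}.
\end{equation}
\end{thm}

Our a priori estimate is uniform at small scales, so it also applies to the flat equation.

\begin{thm}[Global well-posedness on $\R^d$]\label{flat}
Let $d\ge4$ and $\frac56<s_c<1$. For every $(u_0,u_1)\in\dot H^{s_c}\times\dot H^{s_c-1}(\R^d)$, the local solution of \eqref{nlw} on $\R^d$ constructed in \cite{LS} is global. There is $A<\infty$ such that $(|u|-A)_+\in L^q(\R\times\R^d)$.
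\end{thm}

\begin{rem}
Ma \cite{Ma} treated the conformal power on $\hs$, for radial data with regularity above the critical one. That paper leaves two problems: to reach the critical regularity, and to treat intercritical powers. Theorem \ref{main} answers the second for radial data and $d\ge4$, at the critical regularity. In case (I) it also removes the symmetry.
\end{rem}

\begin{rem}
We do not treat nonradial data with $s_c\le\frac56$, the conformal power itself, or $d=3$. We do not prove scattering in Theorem \ref{flat}. See Section \ref{future}.
\end{rem}

\subsection{Review of backgrounds}

On $\R^d$ the scaling $u\mapsto L^{2/(p-1)}u(Lt,Lx)$ preserves both the equation and the $\dot H^{s_c}\times\dot H^{s_c-1}$ norm. In this space the problem is locally well-posed \cite{LS}, and at lower regularity it is ill-posed \cite{CCT}. It is conjectured that the local solutions are global, on $\R^d$ as well as on $\hs$; see \cite[Section 1.2]{Ma}. No conservation law is available at this regularity.

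The usual strategy is to write $u=v+w$, where $v$ has finite energy and $w$ is small in the critical norm, and to bound the growth of the energy of $v$. At the critical regularity there is no power of the cutoff frequency to spare. One therefore cannot afford to add up errors over short time intervals, and needs a spacetime estimate for $v$ with the right dependence on the energy. For radial data this is supplied by the Morawetz estimate centered at the origin. Without symmetry the solution may concentrate anywhere.

\subsection{Review of past results}

Fourier truncation goes back to Bourgain \cite{Bo}. For the cubic wave equation on $\R^3$, where $s_c=\frac12$, general data were treated for $s>\frac34$ in \cite{KPV,GP} and for $s>\frac{13}{18}$ in \cite{Roy}. Results in higher dimensions, again above the critical regularity, are in \cite{MZ}. Dodson proved global well-posedness and scattering at the critical regularity for radial data, in \cite{D1,D2} for $d=3$ and in \cite{D3,D4} for $d\ge4$. The paper \cite{D4} is the Euclidean counterpart of case (II). For nonradial data on $\R^3$, Dodson, Lawrie, Mendelson and Murphy \cite{DLMM} proved scattering under the assumption that the critical norm stays bounded. Su and Zhao \cite{SZ} recently reached all subcritical regularities for the nonradial cubic Schr\"odinger equation on $\R^3$.

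On $\hs$, Anker and Pierfelice \cite{AP} proved Strichartz estimates and small data results. Large rough data were studied in \cite{Ma0,Ma}. For $d\ge4$ and $s_c<1$ we know of no earlier unconditional result for general large data in the critical space, in either geometry.

Our proof borrows several ideas. The smoothing operator and the use of an interaction Morawetz estimate come from \cite{CKSTT}; an equal-time interaction estimate for waves appears in \cite{D5}. Estimating high frequencies on the whole time interval at once follows the long-time Strichartz estimates of \cite{D0}. Determinants of divergence-free tensors were used for spacetime bounds by Serre \cite{Se}. For one-point Morawetz estimates on $\hs$ see \cite{IS,Ma}, and for other weighted $L^2$ estimates for waves see \cite{KS}.

\subsection{Outline of the paper}

In Section 2 we prove a weighted $L^2$ estimate, in which the weight is measured only near light cones. Since the energy flux bounds $|v|^{p+1}$ on every cone, it shows that the potential $|v|^{p-1}$ is a small perturbation at high frequencies for all time.

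In Section 3 we prove Morawetz estimates. The main one says, roughly, that an approximate solution with energy $E$ satisfies
\[
\iiiint_{\dist(x,x')\le1}\frac{|v(t,x)|^{p+1}\,|\nabla_{t,x}v(t',x')|^2}{\dist(x,x')^2}\,dx\,dt\,dx'\,dt'\lesssim E^2 .
\]

In Section 4 we prove the theorems. At low frequencies we split the potential in two. One part is controlled by the inequality above, and the other is small in the sense of Section 2.

\section{Preliminaries}

From now on $s=s_c$, $\kappa=2-2s\in(0,1)$ and $n=d-1\ge3$. Then
\begin{equation}\label{exps}
p<3,\qquad q_0<p+1<q,\qquad \frac4{p-1}=n-1+\kappa,\qquad \frac1{q_0'}=\frac1{q_0}+\frac{p-1}q .
\end{equation}
Constants may depend on $d$ and $p$, and $c>0$ denotes a small exponent which may change from line to line. We write $\partial=(\partial_t,\nabla)$. For a function of $(t,x)$, $\|\cdot\|_b$ is the $L^b_{t,x}$ norm. We fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

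\subsection{Analysis on $\hs$}

The metric is $\bg=dr^2+\sinh^2r\,d\theta^2$. For a radial kernel $k$ we put
\[
k*g(x)=\int k(\dist(x,x'))g(x')\,dx',\qquad \langle g,h\rangle_k=\int g\,(k*h).
\]
Let $y=\sinh r$ and $\Delta_y=\partial_y^2+ny^{-1}\partial_y$. On radial functions,
\begin{equation}\label{lap}
\Delta=(1+y^2)\Delta_y+y\partial_y .
\end{equation}
Let $D=\sqrt{-\Delta}\ge n/2$ and $\|g\|_{H^\sigma}=\|D^\sigma g\|_2$. We use the Sobolev embeddings, Hardy's inequality $\|(1+r^{-1})g\|_2\lesssim\|\nabla g\|_2$, and the Riesz transform bound $\|\nabla g\|_b\lesssim\|Dg\|_b$ for $1<b<\infty$ \cite{St}.

The kernel of $b(D)$ is a constant multiple of
\[
\int_0^\infty b\big(\sqrt{\zeta^2+n^2/4}\big)\varphi_\zeta(r)|\mathbf c(\zeta)|^{-2}\,d\zeta ,
\]
where $|\mathbf c|^{-2}$ is a symbol of order $n$ and $\varphi_\zeta$ is the spherical function, $|\varphi_\zeta|\le1$. For $\zeta\ge1$,
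\begin{equation}\label{sph}
\varphi_\zeta(r)=\sum_\pm e^{\pm i\zeta r}\phi_\pm(\zeta,r),\qquad |\partial_\zeta^k\phi_\pm|\lesssim_k\zeta^{-k}(1+\zeta\sinh r)^{-n/2}.
\end{equation}
For $r\ge1$ this is the Harish-Chandra expansion \cite[Section 2]{AP}. For $r\le1$ it is the endpoint asymptotics of Mehler's integral
\[
\varphi_\zeta(r)=C(\sinh r)^{2-d}\int_{-r}^r(\cosh r-\cosh\tau)^{\frac{d-3}2}e^{i\zeta\tau}\,d\tau .
\]

\subsection{Littlewood--Paley operators}

Fix a dyadic $\lambda_0\ge10d$. Let $P_{\lambda_0}=\chi(D/\lambda_0)$, and $P_\lambda=\chi(D/\lambda)-\chi(2D/\lambda)$ for dyadic $\lambda>\lambda_0$. We write $u_\lambda=P_\lambda u$ and $u_{\le\lambda}=\chi(D/\lambda)u$.

For $\lambda>\lambda_0$, a \emph{frequency $\lambda$ operator} is an operator $b(D/\lambda)$ or $\lambda^{-1}\nabla b(D/\lambda)$, with $b$ in a fixed bounded subset of $C_c^\infty([\frac14,4])$.

\begin{lem}[Kernel estimate]\label{kernel}
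If $B_1,B_2$ are frequency $\lambda$ operators, the kernel of $B_1e^{itD}B_2^*$ is
\[
O\big(\lambda^de^{-r}\langle\lambda t\rangle^{-n/2}\langle\lambda(|t|-r)\rangle^{-10}\big),\qquad r=\dist(x,x').
\]
\end{lem}

\begin{proof}
We have $\varphi_\zeta'=-d^{-1}(\zeta^2+n^2/4)\sinh r\,\varphi_\zeta^{(d+2)}$, where the last factor is the spherical function of $\mathbb H^{d+2}$. Together with the radial equation, this shows that $\zeta^{-1}\varphi_\zeta'$, $\zeta^{-2}\coth r\,\varphi_\zeta'$ and $\zeta^{-2}\varphi_\zeta''$ also have the form \eqref{sph}. So we may ignore the gradients.

If $r\le|t|/2$, the phases $t\sqrt{\zeta^2+n^2/4}\pm r\zeta$ have derivative of size at least $|t|/4$. Integration by parts gives $\lambda^d(1+\lambda\sinh r)^{-n/2}\langle\lambda t\rangle^{-k}$ for every $k$.

If $r\ge|t|/2$, we place $\exp it(\sqrt{\zeta^2+n^2/4}-\zeta)$ in the amplitude. Ten integrations by parts give
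\[
\lambda^d(1+\lambda\sinh r)^{-n/2}\langle t\rangle^{10}\langle\lambda(|t|-r)\rangle^{-10}.
\]
Both bounds suffice, because $n/2>1$.
\end{proof}

\begin{lem}\label{hedberg}
If $g_\nu(t)$ has $D$-spectrum in $[0,2\nu]$ for each dyadic $\nu\ge\lambda_0$, then
\[
\Big\|\sum_\nu|g_\nu|\Big\|_q\lesssim\Big(\sum_\nu\nu^{2s-1}\|g_\nu\|_{q_0}^2\Big)^{\frac{q_0}{2q}}\Big(\sup_\nu\nu^s\|g_\nu\|_{L^\infty_tL^2_x}\Big)^{1-\frac{q_0}q}.
\]
\end{lem}

\begin{proof}
This is Hedberg's argument. Call the last supremum $A$, and let $H=\sup_\nu\nu^{s-1/2}|g_\nu|$. By Bernstein's inequality, $|g_\nu|\lesssim\min(\nu^{d/2-s}A,\nu^{1/2-s}H)$. The sum over $\nu$ is $O(A^{1-q_0/q}H^{q_0/q})$. Now integrate and use $q_0\ge2$.
\end{proof}

\subsection{Strichartz estimates}

By \cite{AP},
\begin{equation}\label{str}
\|e^{itD}g\|_{L^{q_0}(\R\times\hs)}\lesssim\|g\|_{H^{1/2}} .
\end{equation}
We need a weighted companion. Fix $N\ge1$, and a small $\varepsilon>0$ depending only on $d$ and $p$.

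\begin{defn}\label{type}
Let $0<\mu\le N$ and $\beta>0$. A weight $U(t,x)$ has \emph{type $(\mu,\beta)$ at frequency $\lambda$} if $0\le U\le\mu^2$ and
\[
\iint_{r\le R,\ |t-t_0\pm r|\le1/\lambda}e^{-r}U\,dx\,dt\le\beta\mu^{-n}\Big(1+\frac{R\mu^2}\lambda\Big),\qquad r=\dist(x,x_0),
\]
for all $(t_0,x_0)$, both signs and all $R\ge1/\lambda$. We put
\[
[\mu,\beta]=(N/\mu)^\varepsilon\big(\beta^{\frac1{n+2}}+\beta^{\frac1n}\big).
\]
The norm $\|F\|_{Y_\lambda}$ is the infimum of $\|F_0\|_{q_0'}+\sum_j[\mu_j,\beta_j]\|F_j\|_2$ over all pointwise bounds $|F|\le F_0+\sum_jU_j^{1/2}F_j$, where $U_j$ has type $(\mu_j,\beta_j)$ at frequency $\lambda$.
\end{defn}

\begin{prop}[Weighted Strichartz estimate]\label{wstr}
Let $\lambda>\lambda_0$, let $u_{tt}-\Delta u=F+\tilde F$ on $[0,T]$, and put
\begin{equation}\label{Adef}
A_\lambda=\|P_\lambda u[0]\|_{\cH^{1/2}}+\big\||F|+\lambda^{-1}|\nabla\tilde F|\big\|_{Y_\lambda}.
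\end{equation}
Let $\mathbf u$ be $b(D/\lambda)u_\lambda$ or $\lambda^{-1}\partial b(D/\lambda)u_\lambda$, with $b$ as above. Then
\[
\lambda^{1/2}\|\mathbf u\|_{L^\infty_tL^2_x}+\|\mathbf u\|_{q_0}\lesssim A_\lambda,\qquad \|U^{1/2}\mathbf u\|_2\lesssim[\mu,\beta]A_\lambda
\]
for every $U$ of type $(\mu,\beta)$ at frequency $\lambda$. The constants do not depend on $T$ or $N$.
\end{prop}

\begin{proof}
For $i=1,2$ let $B_i$ be a frequency $\lambda$ operator, let $U_i$ have type $(\mu_i,\beta_i)$, and put $k_i=\beta_i^{1/(n+2)}+\beta_i^{1/n}$. As in the Stein--Tomas argument, write $\one_{t>0}=\sum_{R\in2^{\mathbb Z}}\chi_R(t)$, where $\chi_R(t)=\chi(t/R)-\chi(2t/R)$ for $t>0$. Let $\sigma_R$ be the $L^2_{t,x}$ operator norm of
\[
g\mapsto\lambda^{-1}U_1^{1/2}\int\chi_R(t-t')B_1e^{\pm i(t-t')D}B_2^*\big(U_2^{1/2}g\big)(t')\,dt' .
\]
With $l_i=R\mu_i^2/\lambda$ we claim that
\begin{equation}\label{two}
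\sigma_R^2\lesssim l_1l_2,\qquad \sigma_R^2\lesssim\prod_{i=1,2}\beta_il_i^{-n/2}(1+l_i).
\end{equation}
The first bound follows from $U_i\le\mu_i^2$ and unitarity. For the second we use Schur's test. Let $R\ge1/\lambda$. By Lemma \ref{kernel} and a decomposition into conical shells of thickness $1/\lambda$, the integral of the absolute value of the unweighted kernel against $U_i$ is
\[
\lesssim\lambda^{n}(\lambda R)^{-n/2}\beta_i\mu_i^{-n}(1+l_i)=\beta_il_i^{-n/2}(1+l_i).
\]
For $R<1/\lambda$ the bound for $R=1/\lambda$ applies, and it is stronger than the one claimed.

Let $l=(l_1l_2)^{1/2}$, $L=\max(\mu_1/\mu_2,\mu_2/\mu_1)$ and $\beta=L(\beta_1\beta_2)^{1/2}$. By \eqref{two}, $\sigma_R\lesssim\min(l,\beta l^{-n/2}(1+l))$. Since $n\ge3$,
\begin{equation}\label{sumR}
\sum_R\sigma_R^\vartheta\lesssim_\vartheta\big(\beta^{\frac2{n+2}}+\beta^{\frac2n}\big)^\vartheta\le(Lk_1k_2)^\vartheta,\qquad0<\vartheta\le1 .
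\end{equation}
Take $U_1=U_2$, $B_1=B_2$ and $\vartheta=1$, and add the adjoint operator. The $TT^*$ argument gives
\begin{equation}\label{whom}
\|U_i^{1/2}B_ie^{\pm itD}g\|_2\lesssim k_i\lambda^{1/2}\|g\|_{L^2}.
\end{equation}
Now let $U_1,U_2$ be arbitrary again. The Fourier transforms of the $\chi_R$ are bounded in $L^1$, so \eqref{whom} and its dual give $\sigma_R\lesssim k_1k_2$. Combining this with \eqref{sumR} for $\vartheta=\varepsilon$, we get
\[
\sum_R\sigma_R\lesssim L^\varepsilon k_1k_2\le[\mu_1,\beta_1][\mu_2,\beta_2].
\]
This is the retarded estimate between two weighted spaces. The retarded estimates in which a space is $L^{q_0'}$, $L^{q_0}$ or $L^\infty_tL^2_x$ follow from \eqref{str}, \eqref{whom} and the Christ--Kiselev lemma \cite{CK}, since $q_0'<2<q_0$. Finally, apply Duhamel's formula and write $P_\lambda\tilde F=P_\lambda D^{-2}\nabla^*\nabla\tilde F$.
\end{proof}

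The unweighted estimates also hold for $\lambda=\lambda_0$ and sources in $L^{q_0'}$. They give the local theory. Let
\[
\|u\|_{\cB}^2=\sum_\lambda\lambda^{2s-1}\mathsf b_\lambda^2,\qquad\mathsf b_\lambda=\|u_\lambda\|_{q_0}+\lambda^{-1}\|\nabla u_\lambda\|_{q_0}.
\]

\begin{prop}[Local theory]\label{local}
Every datum in $\cH^s$ has a unique maximal solution on an interval $[0,T_+)$. On compact subintervals, $\|u\|_\cB^2+\sum_\lambda\lambda^{2s}\|u_\lambda\|^2_{L^\infty_tL^2_x}<\infty$. If $\|u\|_\cB+\|u\|_{L^\infty_tH^s}$ is finite on $[0,T_+)$, then $T_+=\infty$ and $u$ scatters forward in time. On a set of data for which this quantity is bounded, $u[\cdot]\in L^\infty_t\cH^s$ depends continuously on the datum.
\end{prop}

\begin{proof}
Let $u^*=\sum|u_\lambda|$. In \eqref{Adef} take $-\tilde F=f(u_{\le\lambda})$ and $-F=f(u)-f(u_{\le\lambda})$. By H\"older's inequality and \eqref{exps},
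\begin{equation}\label{nl}
\big\||F|+\lambda^{-1}|\nabla\tilde F|\big\|_{q_0'}\lesssim\|u^*\|_q^{p-1}\sum_\nu\min(1,\nu/\lambda)\mathsf b_\nu .
\end{equation}
The same bound holds for $\lambda_0$ with $\tilde F=0$. Since $0<s-\frac12<1$, the Duhamel term is $O(\|u^*\|_q^{p-1}\|u\|_\cB)$ in the norms of the statement and in $C_t\cH^s$. Lemma \ref{hedberg} gives $\|u^*\|_q\lesssim\|u\|_\cB^{q_0/q}\|u\|_{L^\infty_tH^s}^{1-q_0/q}$. So for small $\delta$ and a short interval, the Duhamel map is a contraction of
\[
\{\|u\|_\cB\le\delta,\ \|u\|_{L^\infty_tH^s}\le C\|u[0]\|_{\cH^s}\}
\]
in the $L^{q_0}$ metric. The same difference estimate gives uniqueness.

If the norms are finite on $[0,T_+)$, then by \eqref{nl} and dominated convergence the Duhamel integral converges in $\cH^s$ as $t\to T_+$. This gives continuation and scattering.

For the last claim, divide time into boundedly many intervals on which $\|u^*\|_q$ is small for both solutions being compared. Then \eqref{str} gives Lipschitz dependence in $\cH^{1/2}$, and \eqref{nl} gives
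\[
\sup_t\|P_\lambda u[t]\|_{\cH^s}\lesssim\sum_\nu\min(\lambda/\nu,\nu/\lambda)^c\|P_\nu u[0]\|_{\cH^s}.
\]
Thus the high frequencies are uniformly small along a convergent sequence of data, and continuity follows.
\end{proof}

\section{Morawetz Estimates}

In this section $v\in C^2([0,T];H^k)$ for all $k$, and
\[
v_{tt}-\Delta v+f(v)=\cN,\qquad e=\tfrac12|\partial v|^2+\tfrac1{p+1}|v|^{p+1}.
\]

\begin{asp}\label{asp}
There are $E>0$, $N\ge1$ and a function $\cE\ge0$ such that
\[
\sup_t\int e\,dx+\|\cN\partial v\|_1\lesssim E,\qquad|v\cN|\le\tfrac{p-1}{2(p+1)}|v|^{p+1}+\cE,\qquad\|\cE\|_1\lesssim E/N .
\]
\end{asp}

All constants below are independent of $E$, $N$ and $T$. A bar denotes $\int_0^Tdt$. Put
\[
m=\overline{v^2},\quad\rho=\overline{|v|^{p+1}},\quad G=\overline{\nabla v\otimes\nabla v},\quad\Lambda=\tfrac12\overline{v_t^2}-\tfrac12\tr G-\tfrac\rho{p+1},\quad\bT=G+\Lambda\bg .
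\]
Thus $\bT$ is the stress tensor integrated in time, and
\begin{equation}\label{ebar}
|\Lambda|\le\bar e=\tr G+\Lambda+\tfrac2{p+1}\rho .
\end{equation}
Multiplying the equation by $\nabla v$ and by $v$, we find
\begin{equation}\label{static}
\operatorname{div}\bT=\bj,\qquad\Lambda=\Pi-\tfrac14\Delta m+\ell,
\end{equation}
where
\[
\bj=[v_t\nabla v]_0^T-\overline{\cN\nabla v},\qquad\Pi=\tfrac{p-1}{2(p+1)}\rho-\tfrac12\overline{v\cN}+\tfrac12\bar\cE,\qquad\ell=\tfrac12[vv_t]_0^T-\tfrac12\bar\cE .
\]
Let $r$ be the distance to an arbitrary point, and let $S=\sinh^2r+N^{-2}$. By Assumption \ref{asp} and Hardy's inequality,
\[
\Pi\gtrsim\rho,\qquad\int|\bj|+\int(1+S^{-1/2})|\ell|\lesssim E .
\]
Hence, whenever $|\nabla a|\lesssim1$ and $|\Delta a|\lesssim1+S^{-1/2}$, we have the Morawetz identity
\begin{equation}\label{mor}
\int\nabla^2a:G+\Pi\,\Delta a-\tfrac14m\,\Delta^2a=-\int\bj\cdot\nabla a-\int\ell\,\Delta a=O(E).
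\end{equation}

\begin{lem}[One-point estimates]\label{one}
The following hold for every center of $r$, every geodesic $\Gamma$, and every system of upper half-space coordinates $(\xi,z)\in\R^n\times\R_+$.
\begin{enumerate}
\item[(i)] $\int\Pi+\int z^2\,\overline{|\nabla_\xi v|^2}\lesssim E$.
\item[(ii)] $\int m\,e^{-\dist(\cdot,\Gamma)/2}\lesssim E$. In particular $\int m\,e^{-r/2}\lesssim E$.
\item[(iii)] $|\int\Lambda\phi|\lesssim E$ for smooth $\phi$ with $|\phi|\lesssim1+S^{-1/2}$ and $|\Delta\phi|\lesssim S^{-3/2}+e^{-r/2}$.
\item[(iv)] $\int\bar e\,e^{-r/2}\lesssim E$, and $\int_{r\le R}\bar e\lesssim E\sinh R$ for $R\ge1/N$.
\item[(v)] $\iint_{|t-t_0\pm r|\le\delta}|v|^{p+1}\,dx\,dt\lesssim\delta E$ for all $t_0$ and $\delta>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Take $a=-\log z$ in \eqref{mor}. Then $\nabla^2a=\bg-da\otimes da$ and $\Delta a=n$.

(ii) In this paragraph $r=\dist(\cdot,\Gamma)$. This function is convex, and the volume density is $\mathcal J=\cosh r\sinh^{d-2}r$. Let
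\[
h=\frac{\mathcal J'}{2\mathcal J},\qquad\mathcal V=h'+h^2=\frac{n^2}4+\frac{(d-2)(d-4)}{4\sinh^2r}+\frac1{4\cosh^2r}.
\]
Take $a=a(r)$ with $a'(0)=0$ and $a''=e^{-r/4}$. Then $\nabla^2a:G\ge a''\overline{v_r^2}$, $0\le\Delta a\lesssim1$, and $\Delta^2a=a''''+4ha'''+4\mathcal Va''+2\mathcal V'a'$. With $\tilde v=\mathcal J^{1/2}v$, integration by parts gives
\begin{align*}
\int_0^\infty\big(a''v_r^2-\tfrac14v^2\Delta^2a\big)\mathcal J\,dr&=\int_0^\infty a''\tilde v_r^2-\tfrac14a''''\tilde v^2-\tfrac12a'\mathcal V'\tilde v^2\,dr\\
&\ge\int_0^\infty|\partial_r(e^{-r/8}\tilde v)|^2\,dr\ge\int_0^\infty\frac{e^{-r/4}}{4r^2}\tilde v^2\,dr .
\end{align*}
We used $\mathcal V'\le0$ and the one-dimensional Hardy inequality. Now apply \eqref{mor}.

(iii) For $1/N\le R\le1$ let $S_R=y^2+R^2$ and $a'=yS_R^{-1/2}$. Then $a$ is convex, $\nabla^2a\gtrsim R^{-1}\bg$ for $r\le R$, and $\Delta a=\cosh r\,(nS_R^{-1/2}+R^2S_R^{-3/2})$. Moreover
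\[
-\Delta_y\big(nS_R^{-1/2}+R^2S_R^{-3/2}\big)=(d-3)\big(nS_R^{-3/2}+6R^2S_R^{-5/2}\big)+15R^4S_R^{-7/2}.
\]
By \eqref{lap}, this differs from $-\Delta^2a$ by $O(S_R^{-1/2})$ when $r\le1$. When $r\ge1$ we have $\Delta^2a=O(e^{-2r})$. So $-\Delta^2a\ge S_R^{-3/2}-Ce^{-2r}$ everywhere. From \eqref{mor} and (ii),
\begin{equation}\label{morR}
\frac1R\int_{r\le R}\tr G+\int S_R^{-1/2}\Pi+\int S_R^{-3/2}m\lesssim E .
\end{equation}
The case $R=1/N$, together with \eqref{static}, (i) and (ii), gives (iii).

(iv) Choose a radial $a$ which vanishes near $0$, with $a''\ge0$ everywhere and $a''=e^{-r/2}$ for $r\ge1$. Then $\nabla^2a\gtrsim e^{-r/2}\bg$ for $r\ge1$, and $|\Delta^2a|\lesssim e^{-r/2}$. By \eqref{mor}, (ii) and \eqref{morR}, both claims hold with $\tr G$ in place of $\bar e$. Now integrate \eqref{ebar} against $\cosh^{-1/2}r$, and against $R^{-1}\chi(r/R)$ for $R\le1$, and use (i), (iii) and \eqref{morR}.

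(v) Multiply $\partial_te-\operatorname{div}(v_t\nabla v)=\cN v_t$ by a bounded increasing function of $t-t_0\pm r$, and use $e-|v_tv_r|\ge|v|^{p+1}/(p+1)$.
\end{proof}

The next lemma controls the lower order terms in the interaction estimate.

\begin{lem}\label{lower}
Let $H=(\one_{r\le2}S^{-1})*\bar e$. Then $H\lesssim NE$ and
\[
\int mH+\langle m,m\rangle_{e^{-2r}}+\int|\ell|H\lesssim E^2 .
\]
\end{lem}

\begin{proof}
The bound $H\lesssim NE$ follows from Lemma \ref{one}(iv).

On $\R^n$, Schur's test gives $\int Ug^2\lesssim\||\xi|^{2-n}*U\|_\infty\int|\nabla g|^2$ for $U\ge0$. We apply this on each horosphere $z=\mathrm{const}$ and use Lemma \ref{one}(i). Since Lemma \ref{one} is invariant under isometries, the first two terms are $O(E^2)$ once we show that
\begin{equation}\label{kato}
\int_{\R^n}U(\xi,1)|\xi|^{2-n}\,d\xi\lesssim E\qquad\text{for }U=H\text{ and }U=e^{-2r}*m .
\end{equation}
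Let $x'=(\xi',z')$ be the variable of integration in the convolution, and let $r'$ be its distance to $(0,1)$.

For $U=H$ only $z'\sim1$ and $|\xi-\xi'|\lesssim1$ occur, and there $S^{-1}\lesssim(|\xi-\xi'|+|1-z'|+N^{-1})^{-5/2}$. The $\xi$-integral is $O((r'+N^{-1})^{-1/2})$ for bounded $r'$, and $O(|\xi'|^{2-n})=O(e^{-r'/2})$ for large $r'$. So Lemma \ref{one}(iv) gives \eqref{kato}.

For $U=e^{-2r}*m$ we use $2\cosh r=(|\xi-\xi'|^2+1+z'^2)/z'$. The $\xi$-integral is bounded by a constant times
\[
\int_{\R^n}\frac{z'^2|\xi|^{2-n}\,d\xi}{(|\xi-\xi'|^2+z'^2)^2}\lesssim\Big(1+\frac{|\xi'|}{z'}\Big)^{-1}\sim e^{-\dist(x',\Gamma)},
\]
where $\Gamma$ is the $z$-axis. So Lemma \ref{one}(ii) gives \eqref{kato}.

For the third term, $\int\bar\cE H\lesssim E^2$, so it suffices to prove $\|Hg\|_{L^2}\lesssim E\|\nabla g\|_{L^2}$. We localize to unit balls. By the Fefferman--Phong inequality \cite{F} it is enough to show that
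\[
|B|^{-1}\int_BH^{5/2}\lesssim(E/R)^{5/2}
\]
for balls $B$ of radius $R\le1$. This is clear if $R\le1/N$. Otherwise, the part of $\bar e$ outside $2B$ contributes $O(E/R)$ to $H$ on $B$. For $\bar e_B=\one_{2B}\bar e$, H\"older's inequality and Lemma \ref{one}(iv) give, on $B$,
\[
(S^{-1}*\bar e_B)^{5/2}\le(S^{-3/8}*\bar e_B)^{3/2}(S^{-31/16}*\bar e_B)\lesssim(ER^{1/4})^{3/2}\,r^{-31/8}*\bar e_B .
\]
Since $\frac{31}8<d$, the average of the right side over $B$ is $O((E/R)^{5/2})$.
\end{proof}

\begin{prop}[Two-time interaction Morawetz estimate]\label{inter}
Let $\Theta(r)=e^{-r/2}(r^2+N^{-2})^{-1}$. Then $\langle\rho+\bar\cE,\bar e\rangle_\Theta\lesssim E^2$.
\end{prop}

\begin{proof}
By Lemma \ref{one}(i) and (iv), the term with $\bar\cE$ and the region $r\ge1$ contribute $O(E^2)$. So it suffices to prove
\begin{equation}\label{goal}
\langle\Pi,\bar e\rangle_{\chi k_0}\lesssim E^2,\qquad k_0=\frac{d-2}{2S}+\frac1{N^2S^2}.
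\end{equation}

\emph{Step 1: a determinant identity.} Let $\psi=C_0\tanh^2r+\psi_1$ with $\psi_1=\chi(r)y^2/S$. We fix $C_0$, independent of $N$, so large that $\psi'\ge0$. Let $a'=\sqrt\psi$. Then $\Phi(x,x')=a(\dist(x,x'))$ is smooth. It is convex on $\hs\times\hs$, because the distance is.

Let $i,j$ denote covariant derivatives in $x$, and $k,l$ covariant derivatives in $x'$. For symmetric tensors define
\[
Q(T_1,T_2)=T_1^{ij}(x)\,T_2^{kl}(x')\,(\Phi_{ij}\Phi_{kl}-\Phi_{il}\Phi_{jk}).
\]
Convexity and the Cauchy--Schwarz inequality give $Q(G,G)\ge0$. Derivatives in $x$ commute with derivatives in $x'$, so
\[
\Phi_{ij}\Phi_{kl}-\Phi_{il}\Phi_{jk}=(\Phi_j\Phi_{kl})_i+(\Phi_l\Phi_{ij})_k-(\Phi_j\Phi_l)_{ik}.
\]
By \eqref{static} and symmetry,
\[
\iint Q(\bT,\bT)=-2\int\bj(x)\cdot\Big(\int\nabla_x\Phi\;\nabla^2_{x'}\Phi:\bT(x')\,dx'\Big)dx+O(\|\bj\|_{L^1}^2).
\]
In polar coordinates $(r,\theta)$ about $x$, the inner integral is
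\[
-\int a'\theta\,(\nabla^2a:G+\Lambda\Delta a).
\]
For $r\le3$, the quotient $a'\Delta a/y$ is a smooth function of $y^2$ whose $j$-th derivative is $O(S^{-1-j})$. For $r\ge2$, $a'\Delta a$ is a constant plus a function which is $O(e^{-2r})$ with its derivatives. Hence the components of $a'\Delta a\,\theta$ satisfy the hypotheses of Lemma \ref{one}(iii). So does $\Delta a$, and therefore $\int\nabla^2a:G=-\int\bj\cdot\nabla a-\int\Lambda\Delta a\lesssim E$. As $\nabla^2a:G\ge0$, the inner integral is $O(E)$, and $\iint Q(\bT,\bT)=O(E^2)$.

Expanding $\bT=G+\Lambda\bg$ and dropping $Q(G,G)$, we obtain
\begin{equation}\label{step1}
2\iint\Lambda(x)Q(\bg,\bT)-\langle\Lambda,\Lambda\rangle_{Q(\bg,\bg)}\le CE^2 .
\end{equation}

\emph{Step 2: reduction to scalar kernels.} Orthogonally to the geodesic from $x$ to $x'$, the Hessian of the distance in either variable is $\coth r$, and the mixed Hessian is $-1/\sinh r$. Hence
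\[
Q(\bg,\bT)=\Big(\tfrac12\psi'\coth r+\psi\big(n+(d-2)y^{-2}\big)\Big)(\tr\bT-\bT_{rr})+\tfrac n2\psi'\coth r\,\bT_{rr}.
\]
We remove the dependence on the direction by using $\operatorname{div}\bT=\bj$ once more. Put
\begin{gather*}
J(r)=\int_r^\infty\frac{\psi(\tau)}{\sinh\tau}\,d\tau,\qquad\gamma=\tfrac{d-2}2\psi\coth r+\tfrac d2J\sinh r,\\
k=\tfrac12\psi'\coth r+\tfrac{d-2}2\psi y^{-2}+\tfrac d2(\psi-J\cosh r).
\end{gather*}
The two coefficients in $Q(\bg,\bT)$ are then $k+\gamma\coth r$ and $k+\gamma'$. Thus
\begin{gather*}
Q(\bg,\bT)=k\tr\bT+\nabla_{x'}(\gamma\nabla_{x'}r):\bT,\\
Q(\bg,\bg)=dk+\gamma'+n\gamma\coth r=2nk+n(dJ\cosh r-\psi).
\end{gather*}
In the first term of \eqref{step1}, the part containing $\gamma$ equals $-2\iint\Lambda(x)\,\gamma\nabla_{x'}r\cdot\bj(x')$. The function $\gamma$ has the properties listed above for $a'\Delta a$. Integrating first in $x$ and using Lemma \ref{one}(iii), we see that this part is $O(E^2)$. Since $\tr\bT=\tr G+d\Lambda$, we arrive at
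\begin{equation}\label{step2}
2\langle\Lambda,\tr G\rangle_k+2\langle\Lambda,\Lambda\rangle_k-n\langle\Lambda,\Lambda\rangle_{dJ\cosh r-\psi}\le CE^2 .
\end{equation}

\emph{Step 3: lower order kernels.} Two kinds of smooth kernels $\mathsf k$ are harmless.
\begin{enumerate}
\item[(A)] Suppose $\mathsf k$ is supported in $r\le2$, $|\mathsf k|\lesssim S^{-1/4}$ and $|\Delta\mathsf k|\lesssim S^{-1}$. If $|g|\lesssim\bar e$, then $|\mathsf k*g|\lesssim E$ by Lemma \ref{one}(iv). So by Lemma \ref{lower},
\[
\langle\Lambda,g\rangle_{\mathsf k}=\int(\Pi+\ell)\,\mathsf k*g-\tfrac14\langle m,g\rangle_{\Delta\mathsf k}=O(E^2).
\]
\item[(B)] Suppose $|\mathsf k|\lesssim1$ and $|\Delta\mathsf k|+|\Delta^2\mathsf k|\lesssim e^{-2r}$. Then $|\mathsf k*\Lambda|+|\Delta\mathsf k*m|\lesssim E$ by Lemma \ref{one}. So by Lemma \ref{lower},
\[
\langle\Lambda,\Lambda\rangle_{\mathsf k}=\int(\Pi+\ell)\big(\mathsf k*\Lambda-\tfrac14\Delta\mathsf k*m\big)+\tfrac1{16}\langle m,m\rangle_{\Delta^2\mathsf k}=O(E^2).
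\]
Also $\langle\Lambda,\rho\rangle_{\mathsf k}$ and $\langle\rho,\rho\rangle_{\mathsf k}$ are $O(E^2)$.
\end{enumerate}
The kernels in \eqref{step2} are linear in $\psi$. For $\tanh^2r$ we find $J=\sech r$, $k=0$ and $dJ\cosh r-\psi=n+\sech^2r$, which is of kind (B). For $\psi_1$, the integral $J_1=\int_r^\infty\chi y/S$ satisfies $|J_1|\lesssim1+|\log S|$ and $|\nabla^jJ_1|\lesssim S^{-j/2}$ for $j=1,2$. For $r\le1$,
\[
k-k_0=\frac{y^2}{N^2S^2}+\frac d2(\psi_1-J_1\cosh r).
\]
So $k-\chi k_0$ and $dJ_1\cosh r-\psi_1$ are of kind (A). Finally $(1-\chi)k_0$ is of kind (B). Therefore
\begin{equation}\label{step3}
\langle\Lambda,\tr G\rangle_{\chi k_0}+\langle\Lambda,\Lambda\rangle_{k_0}\le CE^2 .
\end{equation}

\emph{Step 4: positivity.} Since $d\ge4$,
\begin{equation}\label{super}
-\Delta_yk_0=(d-4)\Big(\frac{d-2}{S^2}+\frac8{N^2S^3}\Big)+\frac{24}{N^4S^4}\ge0 .
\end{equation}
By \eqref{lap}, $-\Delta(\chi k_0)\ge-C\one_{r\le2}S^{-1}$. Hence \eqref{static} and Lemma \ref{lower} give
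\begin{equation}\label{coerc}
\langle\Lambda,g\rangle_{\chi k_0}\ge\langle\Pi,g\rangle_{\chi k_0}-CE^2\qquad\text{whenever }0\le g\lesssim\bar e .
\end{equation}
Next, $k_0$ is a positive definite kernel. Indeed, in the Klein model
\[
\sech\dist(x,x')=\sqrt{1-|x|^2}\sqrt{1-|x'|^2}\sum_{j\ge0}(x\cdot x')^j
\]
is positive definite. Since $S=\cosh^2r-(1-N^{-2})$, the kernel $k_0$ is a power series in $\sech r$ with nonnegative coefficients.

Both terms in \eqref{step3} are thus bounded below by $-CE^2$, so both are $O(E^2)$. By \eqref{coerc}, (B) and the Cauchy--Schwarz inequality for $k_0$,
\[
\langle\rho,\rho\rangle_{k_0}\lesssim|\langle\Lambda,\rho\rangle_{k_0}|+E^2\lesssim E\langle\rho,\rho\rangle_{k_0}^{1/2}+E^2 .
\]
Hence $\langle\rho,\rho\rangle_{k_0}$ and $\langle\Lambda,\rho\rangle_{k_0}$ are $O(E^2)$. By \eqref{ebar} and (B), $\langle\Lambda,\bar e\rangle_{\chi k_0}=O(E^2)$. Now \eqref{coerc} with $g=\bar e$ proves \eqref{goal}.
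\end{proof}

\section{Global Well-posedness and Scattering}

Both theorems follow from one a priori estimate.

\begin{prop}\label{core}
Assume (I) or (II). There are $\eta>0$ and $N_0$, depending only on $d$ and $p$, with the following property. Suppose that $N\ge N_0$ is dyadic and
\begin{equation}\label{small}
\big(1+\|u_0\|_{H^s}^{p-1}\big)\big\|\min(1,D/N)^{1-s}u[0]\big\|_{\cH^s}^2\le\eta .
\end{equation}
Then on $[0,T_+)$ we have
\begin{equation}\label{concl}
\|u\|_\cB+\|u\|_{L^\infty_tH^s}\le C(N),\qquad\|u\|_q^q\lesssim N,\qquad\big\|(|u|-N^{\frac2{p-1}})_+\big\|_q\le1 .
\end{equation}
\end{prop}

We deduce the theorems first.

\begin{proof}[Proof of Theorem \ref{main}]
By dominated convergence, \eqref{small} holds for some $N$ on a neighborhood of any given datum. Apply Propositions \ref{core} and \ref{local} in both time directions. If $u[0]\in\cH^\sigma$, the left side of \eqref{small} is $O(N^{-2(\sigma-s)}(1+\|u[0]\|_{\cH^\sigma})^{p+1})$. This gives \eqref{poly}.
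\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
We use the standard local theory in $\dot\cH^s=\dot H^s\times\dot H^{s-1}$ based on \cite{LS}. Small data give global solutions in $L^q$. Solutions depend continuously on the data and have finite speed of propagation. They continue as long as the $L^q$ norm is finite.

Choose $g\in C_c^\infty\times C_c^\infty$ within $\delta$ of $(u_0,u_1)$ in $\dot\cH^s$. Let $g'\in C_c^\infty\times C_c^\infty$ be within $2\delta$ of $g$. For large dyadic $L$, regard
\[
\big(L^{\frac2{p-1}}g_0'(Lx),\ L^{\frac2{p-1}+1}g_1'(Lx)\big)
\]
as data on $\hs$ in normal coordinates. For functions supported in the unit ball, the hyperbolic and Euclidean inhomogeneous Sobolev norms are equivalent. So for $N=N_1L$, the left side of \eqref{small} is at most
\[
C(u_0,u_1)\big(N_1^{s-1}\|g\|_{\dot H^1\times L^2}+\delta\big)^2 .
\]
We choose $\delta$, then $g$, then a dyadic $N_1$, so that this is at most $\eta$. Put $A=N_1^{2/(p-1)}$.

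Scale the hyperbolic solutions back by $L$. They solve \eqref{nlw} with data $g'$, for metrics which converge smoothly to the flat one. They are supported in a fixed cone, and their conserved energies are bounded. A subsequence therefore converges almost everywhere to a weak solution $u'$ on $\R^d$ with data $g'$. The $L^q$ norm is scale invariant, so \eqref{concl} and Fatou's lemma give
\begin{equation}\label{flatbd}
\|(|u'|-A)_+\|_{L^q([0,\infty)\times\R^d)}\le1 .
\end{equation}
In particular $u'\in L^{q_0}\cap L^q$ on bounded time intervals. By the $L^{q_0}$ difference estimate, $u'$ is the strong solution with data $g'$.

Let $g'\to(u_0,u_1)$. Then \eqref{flatbd} holds for $u$ on $[0,T_+)$. By the small data theory and finite speed of propagation, $u\in L^q(\{|x|\ge R+t\})$ for some $R$. If $T_+<\infty$, the rest of $[0,T_+)\times\R^d$ has finite measure. Then $u\in L^q([0,T_+)\times\R^d)$, a contradiction. Negative times are treated in the same way.
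\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
We use a large constant $K$. We then take $\eta$ so small that each factor $K^C\eta^c$ below is as small as we wish, and finally we take $N_0$ large. Implicit constants do not depend on $K$, $\eta$, $N$ or $T$. Put
\[
E=\eta N^\kappa\ge1,\qquad\hl=\lambda/N,\qquad\hm=\mu/N .
\]
Note that $(E/N)^{1/2}=\eta^{1/2}N^{1/2-s}$.

\emph{Step 1: the bootstrap.} Fix an even real $\phi\in C_c^\infty(-1,1)$ with integral $1$, and let
\[
I=\int\phi(\tau)\cos(\tau D/N)\,d\tau,\qquad v=Iu,\qquad w=u-v .
\]
The kernel of $I$ is $O(N^d)$. By finite speed of propagation it is supported in $r\le1/N$ and has integral $1$. On the range of $P_\lambda$, the operators $I$ and $1-I$ are frequency $\lambda$ operators multiplied by $\min(1,\hl^{-2})$ and $\min(1,\hl^2)$ respectively. The function $v$ has the regularity required in Section 3, with $\cN=f(v)-If(u)$. By \eqref{small} and the inequality $\|g\|_{p+1}^{p+1}\lesssim\|g\|_{H^s}^{p-1}\|\nabla g\|_2^2$, its initial energy is $O(E)$.

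Let
\[
\omega(r)=N^de^{-Nr},\qquad M=\omega*|u|,\qquad W=M^{p-1}.
\]
Then
\begin{equation}\label{slow}
|v|\lesssim M,\qquad M(t,x)\le e^{N\dist(x,x')}M(t,x').
\end{equation}
Put $\mathsf w_N=w_{\le N}$, $\mathsf w_\nu=w_\nu$ for $\nu>N$, and $w^*=\sum_{\nu\ge N}|\mathsf w_\nu|$. On $[0,T]$, $T<T_+$, define
\begin{gather*}
\|g\|_X=\|g\|_{q_0}+K\|W^{1/2}g\|_2,\\
X_\nu=\|\mathsf w_\nu\|_X+\nu^{-1}\|\nabla\mathsf w_\nu\|_X+\nu^{1/2}\|\mathsf w_\nu\|_{L^\infty_tL^2_x},\\
Z(T)=(NE)^{-1/2}\|\partial v\|_X+\eta^{-1/2}\Big(\sum_{\nu\ge N}\nu^{2s-1}X_\nu^2\Big)^{1/2}.
\end{gather*}
The weight $W$ is bounded on $[0,T]\times\hs$, so $Z$ is finite and continuous by Proposition \ref{local}. By \eqref{small}, $Z(0)\lesssim1$. We assume $Z(T)\le K$ and prove $Z(T)\lesssim1$.

The assumption and Lemma \ref{hedberg} give
\begin{equation}\label{boot}
\begin{gathered}
\|W^{1/2}\partial v\|_2+N\|W^{1/2}w\|_2\lesssim(NE)^{1/2},\\
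\|w\|_{q_0}\lesssim K(E/N)^{1/2},\qquad\|w^*\|_q\lesssim K\eta^{1/2}.
\end{gathered}
\end{equation}
Interpolating the last two bounds, $\|w\|_{p+1}^{p+1}\lesssim(K\eta^{1/2})^{p+1}N^{1-2s}\le E/N$.

\emph{Step 2: the error term.} Let
\[
h(t,x)=\int\omega(\dist(x,x'))\big(|v(t,x')-v(t,x)|+|w(t,x')|\big)\,dx' .
\]
Bound the difference by the integral of $|\nabla v|$ along the geodesic, and move the weight with \eqref{slow}. Spherical means are contractions on $L^2$, and $p<3$. So for large $N$,
\begin{align*}
\|W^{1/2}h\|_2&\lesssim\int_0^\infty\omega(r)e^{\frac{p-1}2Nr}\big(r\|W^{1/2}\nabla v\|_2+\|W^{1/2}w\|_2\big)\sinh^nr\,dr\\
&\lesssim(E/N)^{1/2}.
\end{align*}
Since $\cN(x)=\int I(x,x')\big(f(v(x))-f(u(x'))\big)dx'$, we have
\[
|\cN|\lesssim Wh+\omega*|w|^p .
\]
Hence $\|\cN\partial v\|_1\lesssim E+\|w\|_q^{p-1}\|w\|_{q_0}\|\partial v\|_{q_0}\lesssim E$. In particular the energy of $v$ stays $O(E)$.

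Let $\cE=C(Wh^2+\omega*|w|^{p+1})$, so that $\|\cE\|_1\lesssim E/N$. From $M\lesssim|v|+h$ we get $M^{p+1}\lesssim Wv^2+Wh^2$. Young's inequality then gives
\begin{equation}\label{Mv}
M^{p+1}\lesssim|v|^{p+1}+\cE .
\end{equation}
It also gives $|v\cN|\le\frac{p-1}{2(p+1)}|v|^{p+1}+\cE$ if $C$ is large. So Assumption \ref{asp} holds. By Lemma \ref{one}(i),
\begin{equation}\label{pot}
\|u\|_{p+1}^{p+1}+\|M\|_{p+1}^{p+1}\lesssim E .
\end{equation}

\emph{Step 3: the level sets of $W$.} By H\"older's and Sobolev's inequalities,
\begin{equation}\label{sup}
M\lesssim N^{\frac{d-2}2}\|\nabla v\|_{L^\infty_tL^2_x}+N^{\frac d2}\|w\|_{L^\infty_tL^2_x}\lesssim K\eta^{1/2}N^{\frac2{p-1}} .
\end{equation}
So $W=\sum_\mu W_\mu$, where $W_\mu=W\one_{\mu^2/4<W\le\mu^2}$ and $\mu\le N$ runs over $2^{\mathbb Z}$. By \eqref{exps},
\begin{equation}\label{WM}
W_\mu\lesssim\mu^{1-\kappa-n}M^{p+1}.
\end{equation}
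By \eqref{Mv} and Lemma \ref{one}(v), $W_\mu$ has type $(\mu,C\beta_{\mu,\lambda})$ at frequency $\lambda$, where
\begin{equation}\label{beta}
\beta_{\mu,\lambda}=\frac{E\mu^{1-\kappa}}{\min(\lambda,N)}=\frac{\eta\hm^{1-\kappa}}{\min(\hl,1)},\qquad\sum_\mu[\mu,\beta_{\mu,\lambda}]\lesssim\eta^c\max(1,\hl^{-1/3}).
\end{equation}
Here we used $\kappa<1$ and took $\varepsilon$ small. Thus $W$ is a small potential at frequencies above $N$. At lower frequencies we use the next lemma, which is proved in Sections \ref{caseI} and \ref{caseII}.

\begin{lem}\label{key}
There is a set $\cG\subset[0,T]\times\hs$ such that, for all $\lambda_0<\lambda\le N$:
\begin{enumerate}
\item[(a)] $K\|\one_{\cG^c}W^{1/2}\partial v\|_2\lesssim(NE)^{1/2}$;
\item[(b)] $\one_\cG W_\mu$ has type $(\mu,\beta'_{\mu,\lambda})$ at frequency $\lambda$, with $K\sum_\mu[\mu,\beta'_{\mu,\lambda}]\lesssim1$;
\item[(c)] $f(v)=F+\tilde F$ with $\|\lambda|F|+|\nabla\tilde F|\|_{Y_\lambda}\lesssim\hl^c(NE)^{1/2}$.
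\end{enumerate}
\end{lem}

\emph{Step 4: the source terms.} We estimate the quantities $A_\lambda$ of \eqref{Adef}.

Let $\lambda>N$. Put $u^{(\lambda)}=v+\sum_{N\le\nu\le\lambda}\mathsf w_\nu$, and take $-\tilde F=f(u^{(\lambda)})$ and $-F=f(u)-f(u^{(\lambda)})$. Then
\[
|F|+\lambda^{-1}|\nabla\tilde F|\lesssim\big(W+(w^*)^{p-1}\big)\Big(\sum_{\nu>\lambda}|\mathsf w_\nu|+\lambda^{-1}|\nabla v|+\lambda^{-1}\sum_{N\le\nu\le\lambda}|\nabla\mathsf w_\nu|\Big).
\]
By \eqref{beta} and \eqref{boot}, the $Y_\lambda$ norm of this is
\[
\lesssim K^C\eta^c\Big(\lambda^{-1}\|\nabla v\|_X+\sum_{\nu\ge N}\min(1,\nu/\lambda)X_\nu\Big).
\]
Since $0<s-\frac12<1$, Schur's test and \eqref{small} give
\begin{equation}\label{high}
\sum_{\lambda>N}\lambda^{2s-1}A_\lambda^2\lesssim\eta .
\end{equation}

Let $\lambda_0<\lambda\le N$. By \eqref{small}, $\|P_\lambda u[0]\|_{\cH^{1/2}}\lesssim(E/\lambda)^{1/2}$. Since $|f(u)-f(v)|\lesssim W|w|+|w|^p$, the bounds \eqref{beta} and \eqref{boot} give $\|f(u)-f(v)\|_{Y_\lambda}\lesssim\hl^{-1/3}(E/N)^{1/2}$. With Lemma \ref{key}(c),
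\begin{equation}\label{mid}
\lambda A_\lambda\lesssim\hl^c(NE)^{1/2}.
\end{equation}

At the lowest frequency, \eqref{str} and Bernstein's inequality show that $e^{itD}P_{\lambda_0}$ maps $L^2$ to $L^{q_0}_{t,x}\cap L^{p+1}_{t,x}$. Let $\mathbf u$ be $b(D)u_{\lambda_0}$ or $\partial b(D)u_{\lambda_0}$ with $b$ bounded. Duality, the Christ--Kiselev lemma and \eqref{pot} give
\[
\|\mathbf u\|_{L^\infty_tL^2_x}+\|\mathbf u\|_{q_0}+\|\mathbf u\|_{p+1}\lesssim E^{1/2}+\|f(u)\|_{\frac{p+1}p}\lesssim E^{\frac p{p+1}} .
\]
Moreover $\|W^{1/2}\mathbf u\|_2\le\|M\|_{p+1}^{(p-1)/2}\|\mathbf u\|_{p+1}\lesssim E^{\frac{3p-1}{2p+2}}\le E$. Since $E\le\eta N$,
\begin{equation}\label{low}
\|\mathbf u\|_{L^\infty_tL^2_x}+\|\mathbf u\|_X\lesssim KE\le(NE)^{1/2}.
\end{equation}

\emph{Step 5: closing the bootstrap.} We estimate $W^{1/2}\partial v$ on $\cG^c$ by Lemma \ref{key}(a), and decompose everything else in frequency. Proposition \ref{wstr} applies, with Lemma \ref{key}(b) for $\lambda\le N$ and \eqref{beta} for $\lambda>N$. By \eqref{high}--\eqref{low},
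\[
\|\partial v\|_X\lesssim(NE)^{1/2}+\sum_{\lambda>\lambda_0}\min(1,\hl^{-2})\lambda A_\lambda\lesssim(NE)^{1/2}.
\]
For $w$ we use \eqref{beta} at all frequencies. This gives $X_\nu\lesssim A_\nu$ for $\nu>N$, and
\[
X_N\lesssim N^{-3/2}(NE)^{1/2}+\sum_{\lambda_0<\lambda\le N}\hl^2\big(\hl^{-1/3}+\hl^{-1/2}\big)A_\lambda\lesssim(E/N)^{1/2}.
\]
Hence $Z(T)\le C$ with $C$ independent of $K$. Taking $K>2C$, we conclude that all the bounds above hold on $[0,T_+)$.

The first claim in \eqref{concl} follows from \eqref{high}--\eqref{low}. By \eqref{sup}, $|v|\le N^{2/(p-1)}$, and by \eqref{boot}, $\|w\|_q\le1$. This gives the third claim. It also gives the second, because $\|v\|_q^q\le N^{2s-1}\|v\|_{p+1}^{p+1}\lesssim N$.
\end{proof}

It remains to prove Lemma \ref{key}.

\subsection{Case I: arbitrary data and $s_c>\frac56$}\label{caseI}

Here $\alpha=\frac12(1-3\kappa)\in(0,\frac12)$. Let $\Psi=\Theta*\overline{M^{p+1}}$, a continuous function of $x$. By Proposition \ref{inter} and \eqref{Mv}, $\iint\Psi|\partial v|^2\lesssim E^2$. So for every $\tau>0$,
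\begin{equation}\label{bad}
\iint_{\Psi>\tau}W_\mu|\partial v|^2\,dx\,dt\lesssim\mu^2E^2/\tau .
\end{equation}

On the set $\{\Psi\le\tau\}$ the type of $W_\mu$ improves. Given $x_0$, let $x_1$ be a point of this set nearest to $x_0$. Every $x$ in the set satisfies $\dist(x,x_1)\le2\dist(x,x_0)$. With $r=\dist(x,x_0)$ and $R\ge1/N$ it follows that
\[
\iint_{r\le R,\ \Psi\le\tau}e^{-r}M^{p+1}\,dx\,dt\lesssim R^2\Psi(x_1)\le R^2\tau .
\]
On a conical shell of thickness $1/\lambda$ the same integral is also $O(E/\lambda)$, and therefore it is $O(R(E\tau/\lambda)^{1/2})$. By \eqref{WM},
\begin{equation}\label{good}
\one_{\Psi\le\tau}W_\mu\quad\text{has type}\quad\big(\mu,\ C\mu^{-1-\kappa}(E\lambda\tau)^{1/2}\big)\quad\text{at frequency }\lambda .
\end{equation}

Write $\beta=\beta_{\mu,\lambda}=E\mu^{1-\kappa}/\lambda$, and choose
\[
\tau_\mu=\eta\hm^\alpha\mu^{1+3\kappa}E^{-2},\qquad\tau_{\mu,\lambda}=(1+\beta)^{5/6}\tau_\mu .
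\]
Let $W_\mu^g=\one_{\Psi\le\tau_{\mu,\lambda}}W_\mu$ and $W_\mu^b=W_\mu-W_\mu^g$. We will use that
\begin{equation}\label{trade}
\frac{\mu^2E^2}{\tau_\mu}=\eta^2\hm^\alpha NE,\qquad(1+\beta)^{-1/12}\le\Big(\frac{\hl}{\eta\hm}\Big)^{\alpha/6}.
\end{equation}
By \eqref{beta} and \eqref{good}, $W_\mu^g$ has type $(\mu,\beta'_{\mu,\lambda})$ with
\begin{align*}
\beta'_{\mu,\lambda}&\lesssim\min\Big(\beta,\ (\eta\hm^\alpha/\beta)^{1/2}(1+\beta)^{5/12}\Big)\\
&\lesssim(\eta\hm^\alpha)^{1/3}(1+\beta)^{-1/12}\le(\eta\hm\hl)^{\alpha/6}.
\end{align*}
For the middle inequality, treat $\beta\le1$ and $\beta\ge1$ separately. If $\varepsilon$ is small in terms of $\alpha$, we conclude that
\begin{equation}\label{gsum}
\sum_\mu[\mu,\beta'_{\mu,\lambda}]\lesssim(\eta\hl)^c .
\end{equation}
For the other part, $[\mu,\beta]\lesssim\hm^{-\varepsilon}(1+\beta)^{1/3}$. By \eqref{bad} and \eqref{trade},
\begin{equation}\label{bsum}
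\begin{aligned}
\sum_\mu[\mu,\beta]\,\|(W_\mu^b)^{1/2}\nabla v\|_2&\lesssim(NE)^{1/2}\sum_\mu\eta\hm^{\frac\alpha2-\varepsilon}(1+\beta)^{-1/12}\\
&\lesssim\hl^c(NE)^{1/2}.
\end{aligned}
\end{equation}

Let $\cG=\bigcup_\mu\{W_\mu>0,\ \Psi\le\tau_\mu\}$. This set does not depend on $\lambda$. Part (a) follows by summing \eqref{bad} with $\tau=\tau_\mu$ and using \eqref{trade}. Part (b) follows from \eqref{gsum}, since $\one_\cG W_\mu\le W_\mu^g$. For (c), take $F=0$ and $\tilde F=f(v)$. Then $|\nabla\tilde F|\lesssim\sum_\mu(W_\mu^g+W_\mu^b)|\nabla v|$, and we apply \eqref{gsum}, \eqref{boot} and \eqref{bsum}. \qed

\subsection{Case II: radial data}\label{caseII}

Now $r$ is the distance to the center of symmetry, and we take $\cG=\emptyset$. For radial $g$ and $b\ge1$, the fundamental theorem of calculus gives
\[
|g|^{b+1}\sinh^nr\lesssim\||g|^b\|_{L^2}\|\nabla g\|_{L^2}.
\]
Apply this to $\omega*|v|$ with $b=\frac{p+1}2$, noting that convolution with $\omega$ is a bounded function of $D$. Apply it also to $\omega*|w|$ with $b=1$. With \eqref{sup}, we obtain $M^{(p+3)/2}\sinh^nr\lesssim N^\kappa$.

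By \eqref{exps}, the set $\{W\gtrsim\mu^2\}$ is therefore contained in $\{\sinh r\lesssim\mu^{-1}\hm^{-\kappa/n}\}$. Lemma \ref{one}(iv) yields
\begin{equation}\label{rad}
\mu^2\iint_{W\gtrsim\mu^2}e\,dx\,dt\lesssim\hm^{1-\kappa/n}NE .
\end{equation}
By \eqref{sup}, only $\hm\lesssim(K\eta^{1/2})^{(p-1)/2}$ occur. Summing \eqref{rad} proves (a), and (b) is trivial.

For (c), let $V=|v|^{p-1}\lesssim W$, and define its level pieces $V_\mu$ as for $W$. They also have type $(\mu,C\beta_{\mu,\lambda})$. Take $\tilde F=\chi(V/\lambda^2)f(v)$ and $F=f(v)-\tilde F$. Then
\[
\lambda|F|+|\nabla\tilde F|\lesssim\sum_\mu V_\mu^{1/2}\min(\mu,\lambda)\sqrt e .
\]
We have $[\mu,\beta_{\mu,\lambda}]\lesssim\hm^{-\varepsilon-\kappa/3}\max(1,\mu/\lambda)^{1/3}$. By \eqref{rad} and $n\ge3$, the $Y_\lambda$ norm is
\[
\lesssim(NE)^{1/2}\sum_\mu\hm^{\frac{1-\kappa}2-\varepsilon}\min(1,\lambda/\mu)^{2/3}\lesssim\hl^c(NE)^{1/2}.
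\]
This proves Lemma \ref{key}, and with it Proposition \ref{core} and both theorems. \qed

\section{Directions for future investigation}\label{future}

1. \emph{The remaining powers.} The condition $s_c>\frac56$ is used only in Section \ref{caseI}. There we bound the mass of the potential near a light cone by its mass in a whole cylinder. This ignores that the worst potentials concentrate near a single light ray. A refined Strichartz estimate in place of Schur's test may lower the threshold. We expect that reaching $s_c=\frac12$ also requires an interaction estimate which is uniform over Lorentz frames.

2. \emph{Scattering on $\R^d$.} Theorem \ref{flat} controls the large values of $u$ for all time. On $\hs$ the small values are controlled by Lemma \ref{one}(i), which has no Euclidean counterpart. The radial proofs use the conformal structure at this point, and we have not combined it with the truncation used here.

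3. \emph{Dimension three.} Several steps use $d\ge4$. The most important is the sign in \eqref{super}, which fails for $d=3$.

\end{document}
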